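# MONTONEN–OLIVE DUALITY FOR THE ALGEBRA OF LINE OPERATORS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We study the Grothendieck ring of line operators in the holomorphic-B twist of four dimensional $\mathcal N=2$ gauge theory, together with the trace given by the Schur index. For every reductive group $G$ and representation $N$, we construct a basis of Wilson–'t Hooft operators $L_{\lambda,\mu}$. It is characterized by bar invariance and orthonormality to leading order, as proposed in [Gai26].

For adjoint matter and every $G$, we prove that Cherednik's duality carries $L_{\lambda,\mu}$ to the operator $L_{\mu,-\lambda}$ of the Langlands dual group and preserves the trace. Thus all operator products and all Schur correlation functions of these operators are S-duality invariant, as predicted in [Kap06a, Kap06b, GKL12].

## CONTENTS

1\. Introduction

**Chapter 1. Line operators in $\mathcal N=2$ gauge theory.** 2. The algebra of line operators. 3. The Schur trace. 4. The canonical basis.

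**Chapter 2. S-duality.** 5. The duality isomorphism. 6. Invariance of the trace. 7. Invariance of the canonical basis.

## 1. INTRODUCTION

Sections 1.1 and 1.2 describe the setting and the problem. Section 1.3 reviews earlier work, and Section 1.4 states the results.

**1.1. Background: Line operators in the holomorphic-B twist.** Let $G$ be a connected complex reductive group, $N$ a representation, and $Y=N/G$. In [But20, §19], Butson describes the holomorphic-B twist of the corresponding gauge theory through its category of line operators
$$\mathrm{IndCoh}(\mathcal Z(Y)),\qquad \mathcal Z(Y)=Y_{\mathcal O}\times_{Y_{\mathcal K}}Y_{\mathcal O}.$$
He studies the endomorphisms of the unit object. For superconformal theories, he relates them to the chiral algebra $\mathcal D^{\rm ch}(Y)$ of [BLL+15].

The compact objects of this category, taken equivariantly for loop rotation and a flavour torus, span the quantized K-theoretic Coulomb branch $A(G,N)$ of [BFN18]. The Schur index with a line operator inserted is a twisted trace $\operatorname{Tr}$ on this algebra. In the superconformal case, $\operatorname{Tr}(1)$ is the supercharacter of $\mathcal D^{\rm ch}(Y)$.

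**1.2. Motivation: S-duality.** Kapustin introduced the twist in order to test Montonen–Olive duality [Kap06b]. The theory should have Wilson–'t Hooft operators $L_{\lambda,\mu}$, labelled by a magnetic coweight $\lambda$ and an electric weight $\mu$ modulo the Weyl group [Kap06a]. For adjoint $N$, the theories for $G$ and $G^\vee$ should be equivalent, with charges related by $(\lambda,\mu)\mapsto(\mu,-\lambda)$. In particular, products and correlation functions of these operators should agree.

There are two obstacles. First, for non-minuscule $\lambda$ the charges specify only the leading term of $L_{\lambda,\mu}$, and the lower terms, called monopole bubbling, must be determined. Second, both the notion of leading term and the formula for $\operatorname{Tr}$ diagonalize the Wilson operators, so neither is visibly compatible with the duality.

**1.3. Review of earlier work.** For adjoint $N$, the algebra $A(G,N)$ is a form of the spherical double affine Hecke algebra, by work of Vasserot and Varagnolo–Vasserot [VV10]. An isomorphism between the algebras for $G$ and $G^\vee$ over the field of parameters therefore follows from Cherednik's duality [Che95]. The question is whether it respects the individual line operators and the trace.

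Operator products were compared in examples in [KS09], and correlation functions in [GKL12, HLO25]. Categorical forms of the duality are conjectured in [BFM05, CW23]; see [Lia26] for the 't Hooft lines in type A. A related canonical basis of the elliptic Hall algebra was constructed in [Sch12].

Gaiotto [Gai26] proposed axioms for the basis of line operators and conjectured that gauge theories satisfy them. Tang [Tan26] constructs such elements for certain supports in a two-node quiver theory. Our construction uses Lusztig's triangularity argument [Lus93].

The idea of comparing duality frames through positivity of the trace is due to Gaiotto and Teschner [GT24]. Positive traces in rank one were studied in [Kly24, KV25].

**1.4. Overview of results.** The algebra $A(G,N)$ has a bar involution and an automorphism $\rho$, defined in Section 3. Let $s$ be a suitable root of the loop rotation parameter $q$. In Chapter 1 we prove:

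*Theorem* 1.4.1. For every $(G,N)$, the algebra $A(G,N)$ has a basis of bar invariant elements $L_\gamma$, indexed by Weyl orbits of charges $\gamma=(\lambda,\mu)$, such that
$$\operatorname{Tr}(\rho(L_\gamma)L_{\gamma'})=\delta_{\gamma\gamma'}+O(s).$$
Up to signs and flavour characters, these are the only bar invariant elements $a$ with $\operatorname{Tr}(\rho(a)a)=1+O(s)$.

Chapter 2 proves the main result.

*Theorem* 1.4.2. For every connected reductive group $G$, there is an isomorphism
$$S:A(G,\operatorname{Lie}G)\xrightarrow{\ \cong\ }A(G^\vee,\operatorname{Lie}G^\vee)$$
of algebras over the ring of parameters such that
$$S(L_{\lambda,\mu})=L^\vee_{\mu,-\lambda}\quad\text{for all }(\lambda,\mu),\qquad \operatorname{Tr}^\vee\circ S=\operatorname{Tr}.$$

Concretely, the structure constants of the two bases agree, and so do all correlation functions $\operatorname{Tr}(L_{\gamma_1}\cdots L_{\gamma_n})$. Section 7 also treats discrete theta angles and the action of $SL_2(\mathbb Z)$. It shows as well that $S$ extends to a unitary transform which diagonalizes the 't Hooft operators.

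*Warning* 1.4.3. These are results in K-theory, with Wilson–'t Hooft operators defined by Theorem 1.4.1. We expect the $L_\gamma$ to be, up to normalization, the classes of the simple Koszul-perverse sheaves of [CW23]. We do not prove this, and we do not construct an equivalence of categories.

# Chapter 1. Line operators in $\mathcal N=2$ gauge theory

## 2. The algebra of line operators

In this section we describe $A(G,N)$ by difference operators satisfying residue conditions. Such descriptions go back to [GKV97]; see [Kly26] for Coulomb branches.

**2.1. Difference operators.** Let $T\subset G$ be a maximal torus of dimension $r$, with compact form $T_c$, character lattice $X$ and Weyl group $W$. Let $F$ be a torus acting on $N$ and commuting with $G$, such that $N^F=0$. Write the weights of $T\times F$ on $N$ as $y_\xi x^\xi$, and cover $F$ so that each $y_\xi$ has a square root. Products over $\xi$ run over these weights with multiplicity. Products over $\alpha$ run over the roots.

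Let $\Lambda\supset X_*(T)$ be a lattice in $X_*(T)_{\mathbb Q}$ on which all $\alpha$ and $\xi$ are integral. The gauge theory has $\Lambda=X_*(T)$; a larger lattice will let us treat all global forms at once. Fix $W$-invariant Euclidean norms on $\Lambda_{\mathbb R}$ and $X_{\mathbb R}$.

Put $v=q^{1/2}$. Choose a root $s$ of $q$ such that $v^{1/2}$ and all $v^{\langle\lambda,\mu\rangle}$, for $\lambda\in\Lambda$ and $\mu\in X$, are powers of $s$. Set
$$\Bbbk=\mathbb Z[X^*(F)][s^{\pm1}],\qquad B=\Bbbk[X],\qquad R=B^W,\qquad B_{\rm loc}=B[(1-q^kx^\alpha)^{-1}]_{\alpha,\,k\in\mathbb Z}.$$
Let $(D^\lambda f)(x)=f(q^\lambda x)$, and let $\mathcal D$ be the domain of operators $a=\sum_{\lambda\in\Lambda}a_\lambda D^\lambda$ with $a_\lambda\in\operatorname{Frac}B$. By independence of characters, such an operator is determined by its restriction to $R$.

Write $(z)_n=\prod_{0\le j<n}(1-q^jz)$, and put
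$$m_\lambda=\prod_{\xi(\lambda)>0}y_\xi^{-\xi(\lambda)/2}(vy_\xi x^\xi)_{\xi(\lambda)},\qquad e_\lambda=\frac{m_\lambda}{\prod_{\alpha(\lambda)>0}v^{\alpha(\lambda)/2}(x^\alpha)_{\alpha(\lambda)}}.$$

*Definition* 2.1.1. Let $A$ be the set of $W$-invariant $a\in\mathcal D$ such that $a(R)\subset R$ and $a_\lambda\in m_\lambda B_{\rm loc}$ for all $\lambda$. The *bubbling coefficients* $g_\lambda(a)$ are the functions of $u=v^\lambda x$ defined by
$$a_\lambda(x)=e_\lambda(x)\,g_\lambda(a)(u).$$

Since $m_{\lambda+\nu}$ divides $m_\lambda\cdot D^\lambda(m_\nu)$, the set $A$ is an algebra. It contains the algebra $R$ of Wilson operators.

We write $\widetilde W=\Lambda\rtimes W$ and $\delta_+=\prod_{\alpha>0}(1-x^\alpha)$. The Weyl operator $\pi(f)=\sum_{w\in W}w(f/\delta_+)$ maps $B$ to $R$, and $\pi(1)=1$.

**2.2. Residues and leading terms.**

*Lemma* 2.2.1. Let $a$ be $W$-invariant with coefficients in $B_{\rm loc}$. Then $a(R)\subset R$ if and only if the following holds along every divisor $x^\alpha=q^k$: each $a_\lambda$ has at most a simple pole, and $a_\lambda+a_{\lambda'}$ is regular, where
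$$\lambda'=\lambda-(\alpha(\lambda)+k)\alpha^\vee.$$

*Proof.* By Gauss's lemma, an element of $B_{\rm loc}$ lies in $B$ if it has no poles over $\mathbb C$. Let $H$ be a component of the divisor, with local ring $\mathcal O_H$. The only nontrivial element of $\widetilde W$ fixing $H$ pointwise is the reflection $\sigma(x)=q^{k\alpha^\vee}\sigma_\alpha x$.

Hence the maps $D^\lambda,D^\nu:R\to\mathcal O_H$ agree modulo the maximal ideal exactly when $\nu\in\{\lambda,\lambda'\}$. Suppose $\lambda'\ne\lambda$. Then $T\to T/W$ is étale at $q^\lambda x$ for general $x\in H$. Since $f(q^{\lambda'}x)=f(q^\lambda\sigma x)$ for $f\in R$, the two maps differ modulo the square of the maximal ideal.

The $\mathcal O_H$-span of the image of $R$ in a finite product $\prod_\lambda\mathcal O_H$ therefore consists of the tuples whose $\lambda$ and $\lambda'$ entries agree on $H$. The stated conditions describe the dual lattice. $\square$

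*Lemma* 2.2.2. Let $a\in A$. The poles of $g_\lambda(a)$ lie on divisors $u^\alpha=v^j$ with $|j|\ge|\alpha(\lambda)|+2$. If $\lambda$ has maximal norm in the support of $a$, then $g_\lambda(a)\in B^{W_\lambda}$.

*Proof.* We may assume $n=\alpha(\lambda)\ge0$. The divisor $x^\alpha=q^k$ is $u^\alpha=v^j$ with $j=n+2k$, and $\alpha(\lambda')=-j$. The function $m_\lambda$ is a unit along it, because each $y_\xi$ is nontrivial.

For $-n<j\le n$, a simple pole of $a_\lambda$ is cancelled by the denominator of $e_\lambda$. For $j=-n$ we have $\lambda'=\lambda$, so there is no pole. For $|j|>n$ we have $|\lambda'|>|\lambda|$, so there is no pole if $\lambda$ has maximal norm. $\square$

We say that $a$ has *leading term* $(\lambda,f)$ if $g_\lambda(a)=f$, and $a_\nu=0$ unless $\nu\in W\lambda$ or $|\nu|<|\lambda|$.

*Lemma* 2.2.3. Every pair $(\lambda,f)$ with $f\in B^{W_\lambda}$ is the leading term of an element of $A$.

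*Proof.* Let $\widetilde W$ act on $\Lambda_{\mathbb R}$, with $D^\lambda$ translating by $-\lambda$. For an affine root $\beta=\alpha+k$, write $x^\beta=q^kx^\alpha$. Fix an irrational $\eta\in(0,1)$, and call the hyperplanes $\xi+j+\eta=0$, $j\in\mathbb Z$, matter walls.

Take $\lambda$ dominant. For small $\epsilon>0$, displace the segment from $-\epsilon\lambda$ to $-(1-\epsilon)\lambda$ by a much smaller generic vector. Moving along it, write from left to right:

- the operator $(1-x^\beta)^{-1}(1-\sigma_\beta)$ for each wall $\beta=\alpha+k=0$ crossed, where $\alpha>0$;
- the factor $1-vq^jy_\xi x^\xi$ for each matter wall crossed with $\xi$ decreasing.

The product $C$ preserves $B$. Its terms are indexed by the ways of folding the segment along root walls.

A folded path ending near $-\nu$ contributes to the terms $D^\nu w$ of $CD^\lambda$. Its coefficient contains the factor of every matter wall that it crosses in the decreasing direction, so it lies in $m_\nu B_{\rm loc}$. The segment represents the shortest element of its double coset. By the subword property of the Bruhat order, any fold gives $|\nu|<|\lambda|$. The unfolded path contributes $e_\lambda\prod_{\alpha(\lambda)>0}(1-x^\alpha)D^\lambda$, up to a unit of $\Bbbk$.

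Thus the restriction of $\pi\circ f(v^\lambda x)CD^\lambda$ to $R$ is the required element, up to a unit. $\square$

**2.3. Comparison with K-theory.**

*Proposition* 2.3.1. For $\Lambda=X_*(T)$, fixed point localization identifies the K-theoretic Coulomb branch $A(G,N)$, with scalars extended to $\Bbbk$, with $A$.

*Proof.* We use the standard properties of localization; see [BFN18, §§5–6] and, for K-theory, [FT19, §8]. With suitable conventions for the equivariant parameters, it embeds $A(G,N)$ in $\mathcal D^W$. The embedding factors through $A(G,0)$, which acts on $R$ and has coefficients in $B_{\rm loc}$ by Bott–Samelson resolution. The coefficient of $D^\lambda$ is divisible by the Euler class $m_\lambda$. So the image lies in $A$.

The stratum indexed by $\lambda$ has K-theory $B^{W_\lambda}$, and every class on it extends to the closure. These extensions realize all leading terms. Lemma 2.2.2 and induction on the support give surjectivity. $\square$

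## 3. The Schur trace

**3.1. The bar involution and the automorphism $\rho$.** For a function $f$, let $\bar f$ be obtained by inverting $s$. Let $f^*$ be obtained by inverting the characters of $T\times F$. Put
$$\delta=\prod_{\alpha>0}(x^{\alpha/2}-x^{-\alpha/2}),\qquad \Xi=\frac{\prod_\xi(vy_\xi x^\xi)_\infty}{\prod_\alpha(vx^\alpha)_\infty},$$
$$\Delta_\lambda(u)=\frac{\prod_\alpha(v^{|\alpha(\lambda)|}u^\alpha)_\infty\,(v^{2+|\alpha(\lambda)|}u^\alpha)_\infty}{\prod_\xi(v^{1+|\xi(\lambda)|}y_\xi u^\xi)_\infty\,(v^{1+|\xi(\lambda)|}y_\xi^{-1}u^{-\xi})_\infty},$$
$$\theta_\lambda(u)=\prod_\xi y_\xi^{\xi(\lambda)/2}\prod_{\xi(\lambda)>0}(-u^\xi)^{\xi(\lambda)}\prod_{\alpha(\lambda)>0}(-u^\alpha)^{-\alpha(\lambda)}.$$
The function $\hat e_\lambda(u)=e_\lambda(v^{-\lambda}u)$ satisfies
$$\overline{\hat e_\lambda}\,\frac{\delta(v^\lambda u)}{\delta(v^{-\lambda}u)}=\hat e_\lambda,\qquad \hat e_\lambda^{\,*}\,\frac{\Xi(v^\lambda u)}{\Xi(v^{-\lambda}u)}=\theta_\lambda^{-1}\hat e_{-\lambda},\qquad \hat e_\lambda\hat e_{-\lambda}\,\Delta_0(v^\lambda u)=\theta_\lambda\Delta_\lambda(u).\tag{3.1.1}$$
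These identities hold separately for each $\xi$ and each pair $\pm\alpha$. To check them, put $\langle z\rangle_n=(v^{1-n}z)_n$, so that the factors of $\hat e_\lambda$ are $\langle y_\xi u^\xi\rangle_n$ and $\langle v^{-1}u^\alpha\rangle_n^{-1}$, up to monomials. The polynomial $\langle z\rangle_n$ is invariant under $v\mapsto v^{-1}$, and
$$\langle z^{-1}\rangle_n=(-z)^{-n}\langle z\rangle_n,\qquad (v^{1-n}z)_\infty=\langle z\rangle_n(v^{1+n}z)_\infty.$$

*Proposition* 3.1.1. There are a ring anti-involution $a\mapsto\bar a$ and a ring automorphism $\rho$ of $A$ such that
$$g_\lambda(\bar a)=\overline{g_\lambda(a)},\qquad g_{-\lambda}(\rho(a))=\theta_\lambda^{-1}g_\lambda(a)^*.$$

*Proof.* Define maps of $\mathcal D$ by
$$\bar a=\delta^{-1}\Big(\sum_\lambda D^\lambda\,\overline{a_\lambda}\Big)\delta,\qquad \rho(a)=\Xi\Big(\sum_\lambda a_\lambda^*D^{-\lambda}\Big)\Xi^{-1}.$$
The first reverses products, the second preserves them, and both preserve $W$-invariance. The formulas for $g_\lambda$ follow from (3.1.1), and they imply the divisibility condition. It remains to show that these operators preserve $R$.

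The operator $\sum a_\lambda^*D^{-\lambda}$ preserves $R$. The rational function $\Xi(x)/\Xi(q^\lambda x)$ is a unit along $x^\alpha=q^k$. Since $\Xi$ is $W$-invariant, it has the same restriction there for $\lambda$ and $\lambda'$. Lemma 2.2.1 gives $\rho(A)\subset A$, and the same argument applies to $\rho^{-1}$.

For the bar involution, let $f\in R$ and put $h_\lambda=D^{-\lambda}(a_\lambda\delta\bar f)$, working on a cover of $T$ if necessary. Then $\delta\,\overline{\bar a(f)}=\sum h_\lambda$. This sum is anti-invariant, so it suffices to show that it is regular.

Fix a divisor $x^\alpha=q^k$ with reflection $\sigma$, and put $\lambda''=\sigma_\alpha\lambda+k\alpha^\vee$. By $W$-invariance,
$$h_{\lambda''}(x)=-(a_{\lambda-k\alpha^\vee}\,\delta\bar f)(q^{-\lambda}\sigma x).$$
By Lemma 2.2.1, this differs from $h_\lambda(\sigma x)$ by a function regular along the divisor. The sum $h_\lambda(x)+h_\lambda(\sigma x)$ is regular there, since the pole is simple. Summing over the involution $\lambda\mapsto\lambda''$ proves the claim. $\square$

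**3.2. The trace and its pairing.**

*Definition* 3.2.1. The Schur trace and the Schur pairing are
$$\operatorname{Tr}(a)=\frac{(q)_\infty^{2r}}{|W|}\int_{T_c}a_0\,\Delta_0,\qquad I(b,a)=\operatorname{Tr}(\rho(b)a).$$

By Lemma 2.2.2, these are series in $\mathbb Z[X^*(F)]((s))$. They converge for $0<|s|<1$ and unitary flavour parameters. The next formula identifies $I$ with the line operator index of [GKL12].

*Proposition* 3.2.2. We have
$$I(b,a)=\frac{(q)_\infty^{2r}}{|W|}\sum_{\lambda\in\Lambda}\int_{T_c}g_\lambda(b)^*\,g_\lambda(a)\,\Delta_\lambda.\tag{3.2.1}$$

*Proof.* We have $(\rho(b)a)_0=\sum_\lambda\rho(b)_{-\lambda}(x)\,a_\lambda(q^{-\lambda}x)$. By (3.1.1), the $\lambda$ term times $\Delta_0(x)$ is the displayed integrand at $u=v^{-\lambda}x$. By Lemma 2.2.2, that integrand is holomorphic near each torus $v^{-\epsilon\lambda}T_c$ with $0\le\epsilon\le1$. So we may shift the contour to $u\in T_c$. $\square$

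In particular, $I$ is a positive definite Hermitian form for $0<s<1$ and unitary flavour parameters. Its Hermitian symmetry gives $\operatorname{Tr}\rho(a)=(\operatorname{Tr}a)^*$, and hence $\operatorname{Tr}(ab)=\operatorname{Tr}(\rho^2(b)a)$.

## 4. The canonical basis

By Lemma 2.2.2, each $g_\lambda(a)$ expands as a Laurent series in $s$ with coefficients in $B_0=\mathbb Z[X\oplus X^*(F)]$. Let $\chi^\lambda_\mu$ be the irreducible character with extremal weight $\mu$ of the Levi subgroup centralizing $\lambda$. The following is the precise form of Theorem 1.4.1.

*Theorem* 4.0.1. For each $\gamma=(\lambda,\mu)\in(\Lambda\times X)/W$, there is a unique bar invariant $L_\gamma\in A$ with leading term $(\lambda,\chi^\lambda_\mu)$ such that
$$g_\nu(L_\gamma)\in sB_0[[s]]\qquad\text{for }\nu\notin W\lambda.$$
Moreover:

1. The $L_\gamma$ form a $\Bbbk$-basis of $A$, and $I(L_\gamma,L_{\gamma'})=\delta_{\gamma\gamma'}+O(s)$.
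2. If $\bar a=a$ and $I(a,a)=1+O(s)$, then $a=\pm zL_\gamma$ for some $\gamma$ and some character $z$ of $F$.
3. The automorphism $\rho$ permutes the elements $\pm zL_\gamma$.

*Proof.* We use induction on $|\lambda|$. By Lemma 2.2.2, the elements already constructed form a basis of the operators supported in $|\nu|<|\lambda|$.

Choose $a$ with the given leading term, by Lemma 2.2.3. Then $a-\bar a=\sum c_{\gamma'}L_{\gamma'}$ with $\bar c_{\gamma'}=-c_{\gamma'}$. Let $c_{\gamma'}^+$ be the part of positive degree in $s$. After subtracting $\sum c^+_{\gamma'}L_{\gamma'}$, we may assume $\bar a=a$.

Now run through the dominant $\nu$ with $|\nu|<|\lambda|$ in order of decreasing norm. The part of $g_\nu(a)$ of degree at most zero in $s$ is $W_\nu$-invariant, so it is a finite sum $\sum c_{\mu'}\chi^\nu_{\mu'}$. Let $c'_{\mu'}\in\Bbbk$ be the bar invariant element whose part of degree at most zero is $c_{\mu'}$. Subtracting $\sum c'_{\mu'}L_{\nu,\mu'}$ corrects $g_\nu$ and leaves the orbits already treated unchanged. This process produces $L_\gamma$.

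If two solutions differed, a coefficient of maximal norm in their difference would be a nonzero bar invariant element of $sB_0[s]$. This is impossible.

For (1), note that $\Delta_\lambda\equiv\prod_{\alpha(\lambda)=0}(1-u^\alpha)$ modulo $s$. Apply (3.2.1) and the Weyl integration formula.

For (2), write $a=\sum c_\gamma L_\gamma$, and let $s^{-d}$ be the lowest power of $s$ in the $c_\gamma$. Bar invariance gives $d\ge0$. The flavour-independent part of the coefficient of $s^{-2d}$ in $I(a,a)$ is the sum of the squares of all integer coefficients occurring in degree $-d$. Hence $d=0$, and there is just one such coefficient, equal to $\pm1$.

Part (3) follows from uniqueness and Proposition 3.1.1, since $\theta_\lambda$ is a signed $W_\lambda$-invariant monomial independent of $s$. $\square$

# Chapter 2. S-duality

Let $\mathfrak g$ be semisimple. We take $G$ simply connected, $N=\mathfrak g$ with a single flavour parameter $y$, and $\Lambda$ the coweight lattice. Thus $(\Lambda,X)=(P^\vee,P)$. The superscript $\vee$ denotes the same constructions for $\mathfrak g^\vee$, over the same ring $\Bbbk$. Arbitrary reductive groups are treated in Section 7.2.

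Put $t=vy$. Then $\theta_\lambda=1$, so that $\rho^2=1$, and
$$e_\lambda=\prod_{\alpha(\lambda)>0}\ \prod_{j=0}^{\alpha(\lambda)-1}c(q^jx^\alpha),\qquad c(z)=\frac{t^{-1/2}-t^{1/2}z}{1-z}.$$
We write $\rho_{\mathfrak g}$ for the half sum of positive roots, and $\chi_\mu$ for the irreducible character of highest weight $\mu$.

## 5. The duality isomorphism

In this section we show that Cherednik's duality is defined on the integral algebra $A$ and commutes with both involutions.

**5.1. The double affine Hecke algebra.** Let $\mathbb H\subset B_{\rm loc}\rtimes\widetilde W$ be generated over $\Bbbk$ by the $x^\mu$, the elements of $\widetilde W$ of length zero, and the operators
$$T_i=t^{1/2}+c(x^{\beta_i})(\sigma_{\beta_i}-1)$$
for the simple affine roots $\beta_i$. It acts faithfully on $B$. Let $W(t)$ be the Poincaré polynomial of $W$, and let a prime on a ring denote inversion of $W(t)$. We recall four facts from [Mac03, §§4.2–4.3, 4.7, 5.3, 5.5].

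**(H1)** For $\tilde w\in\widetilde W$, let $\operatorname{Inv}(\tilde w)=\{\beta>0:\tilde w^{-1}\beta<0\}$. Then $T(\tilde w)$ is $\prod_{\beta\in\operatorname{Inv}(\tilde w)}c(x^\beta)\,\tilde w$ plus lower terms in the Bruhat order. The algebra $\mathbb H$ is also generated by the $x^\mu$, the finite $T_i$, and commuting elements $Y^\lambda$, where $Y^\lambda=T(D^{-\lambda})$ for dominant $\lambda$.

**(H2)** The symmetrizer $\mathbf e$ projects $B'$ onto $R'$, and
$$W(t)\,\mathbf e=\sum_{w\in W}t^{\ell(w)/2}T(w)=\sum_{w\in W}w\circ\prod_{\alpha<0}\frac{1-tx^\alpha}{1-x^\alpha}.$$

**(H3)** For $f\in\Bbbk[\Lambda]^W$, the operator $f(Y^{-1})$ commutes with $\mathbf e$. It acts triangularly on the orbit sums in $R$, with diagonal entry $f(q^\mu t^{\rho_{\mathfrak g}})$ at the dominant weight $\mu$.

**(H4)** There is a $\Bbbk$-linear anti-isomorphism $\omega:\mathbb H\to\mathbb H^\vee$ that fixes the finite $T_i$ and sends $x^\mu\mapsto Y^{-\mu}$ and $Y^\lambda\mapsto x^{-\lambda}$.

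*Lemma* 5.1.1. Restriction of operators to $R'$ identifies $\mathbf e\mathbb H'\mathbf e$ with $A'$.

*Proof.* Restriction is injective, and its image consists of $W$-invariant operators preserving $R'$.

In any element of $\mathbb H$, the coefficient of $\tilde w$ is divisible by $\prod_{\beta\in\operatorname{Inv}(\tilde w)}(1-tx^\beta)$. Indeed, this holds for the generators, and $\operatorname{Inv}(\tilde w_1\tilde w_2)\subset\operatorname{Inv}(\tilde w_1)\cup\tilde w_1\operatorname{Inv}(\tilde w_2)$. For dominant $\lambda$ and $w\in W$, the set $\operatorname{Inv}(D^\lambda w)$ contains all $\alpha+j$ with $0\le j<\alpha(\lambda)$. So the image lies in $A'$.

Now take $\lambda$ antidominant and $f\in B^{W_\lambda}$. The shortest element $\tilde w$ of $WD^\lambda W$ lies in $D^\lambda W$, and its inversions are the $\alpha+j$ with $1\le j<\alpha(\lambda)$. By (H1) and (H2), the element $\mathbf e\,f(v^\lambda x)T(\tilde w)\,\mathbf e$ has leading term $(\lambda,f)$, up to a power of $t^{1/2}$ and the factor $W_\lambda(t)/W(t)$. These are units, so Lemma 2.2.2 gives surjectivity. $\square$

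**5.2. Macdonald operators.** For $f=\sum f_\lambda z^\lambda\in\Bbbk[\Lambda]^W$, let $H_f\in A$ be the restriction of $f(Y^{-1})$ to $R$.

*Lemma* 5.2.1. The operator $H_f$ is the unique element of $A$ with the following property. For every system of simple roots $\alpha_i$, each $g_\lambda(H_f)$ is a function of the $u^{\alpha_i}$ that is regular where they all vanish and takes the value $f_\lambda$ there. The operator $H_{\chi_\lambda}$ has leading term $(\lambda,1)$.

*Proof.* The coefficients of $H_f$ are polynomials in the $(1-q^kx^\alpha)^{-1}$. So they are regular at the point $x^{\alpha_i}=0$ for the standard simple roots. Let $b_\lambda$ be their values there. Comparing the coefficients of $x^{w_0\mu}$ in (H3) gives
$$\sum_\lambda b_\lambda q^{\langle\lambda,w_0\mu\rangle}=f(q^{w_0\mu}t^{-\rho_{\mathfrak g}})$$
for all dominant $\mu$. Thus $b_\lambda=f_\lambda t^{-\langle\lambda,\rho_{\mathfrak g}\rangle}$. The value of $e_\lambda$ at this point is $t^{-\langle\lambda,\rho_{\mathfrak g}\rangle}$, which proves the property for the standard system. The other systems follow by $W$-invariance.

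Suppose an element of $A$ has this property, and $\lambda$ has maximal norm in its support. Then $g_\lambda$ is a Laurent polynomial in $u$ that is regular at all of these points, so it is the constant $f_\lambda$. This gives the leading term. Applied with $f=0$, it gives uniqueness. $\square$

By Proposition 3.1.1, it follows that
$$\overline{H_f}=H_{\bar f},\qquad \rho(H_f)=H_{f^*}.\tag{5.2.1}$$

Inverting $x$, $y$ and $s$ simultaneously fixes each $e_\lambda$ and commutes with each $D^\lambda$. It therefore defines an automorphism of $A$. Composing it with the bar involution and $\rho$ gives a $\Bbbk$-linear anti-automorphism $\jmath$ with $g_\lambda(\jmath a)=g_{-\lambda}(a)$. This map fixes $R$ and sends $H_f$ to $H_{f^-}$, where $f^-(z)=f(z^{-1})$.

**5.3. Construction of $S$.** Define $S=\omega\circ\jmath:A'\to(A^\vee)'$. It is an isomorphism of algebras, and
$$S(f)=H^\vee_f\quad(f\in R),\qquad S(H_f)=f^-\quad(f\in R^\vee).\tag{5.3.1}$$

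*Proposition* 5.3.1. The map $S$ restricts to an isomorphism $A\to A^\vee$ that commutes with the bar involution and with $\rho$.

*Proof.* First extend scalars to $\operatorname{Frac}\Bbbk$. Let $A_1$ be the subalgebra generated by $R$ and the $H_f$.

An element $w\in W$ fixes $D^\lambda(R)$ pointwise exactly when $w\lambda=\lambda$. By Galois theory, $D^\lambda(R)$ spans $\operatorname{Frac}(B)^{W_\lambda}$ over $\operatorname{Frac}R$. So $\operatorname{Frac}(R)\,H_{\chi_\lambda}R$ realizes every leading coefficient at $\lambda$. By induction on the support, each $a\in A$ satisfies $fa\in A_1$ for some nonzero $f\in R$.

Let $S_1$ be the conjugate of $S$ by either involution. By (5.2.1) and (5.3.1), it agrees with $S$ on $A_1$. Hence $S(f)(S(a)-S_1(a))=0$. Since $\mathcal D^\vee$ is a domain, $S_1=S$.

We know that $S(A)\subset A^\vee[W(vy)^{-1}]$. Applying the bar involution gives $S(A)\subset A^\vee[W(v^{-1}y)^{-1}]$. The two denominators are coprime in $\Bbbk$, and $A^\vee$ is free, so $S(A)\subset A^\vee$. The same argument applies to $S^{-1}$. $\square$

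## 6. Invariance of the trace

In this section we prove:

*Theorem* 6.0.1. $\operatorname{Tr}^\vee\circ S=\operatorname{Tr}$.

6.0.1. *Summary.* Sections 6.1 and 6.2 use positivity to show that the two traces are proportional. Section 6.3 determines the constant by an extremal argument of Szegő type.

It suffices to treat numerical values $0<s<1$ and $|y^{1/2}|=1$. Throughout this section, $A$, $B$ and $R$ denote the resulting complex algebras, and $*$ and $\rho$ are antilinear. The leading terms of the $L_\gamma$ remain independent, so $A$ is still an algebra of difference operators.

The group $\widetilde W$ acts properly discontinuously on $T$. Let $\mathcal F\subset T$ be the set of points with nontrivial stabilizer. It contains all the divisors $x^\alpha=q^k$. For regular dominant $\lambda$ and $f\in B$, put
$$E_\lambda(f)=\sum_{w\in W}w\big(f\,m_\lambda\,\delta_+^{-1}D^\lambda\big)\in A.$$

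**6.1. Two algebraic lemmas.** The algebra $R\otimes R$ acts on $A$ by left and right multiplication. Concretely, $(M\cdot a)_\nu=M(x,q^\nu x)\,a_\nu$.

*Lemma* 6.1.1. Let $\Sigma\subset\Lambda$ be finite and $W$-stable, and let $\lambda\in\Sigma$ be regular. There is an ideal $\mathfrak c(\lambda,\Sigma)\subset B$, whose zero set lies in $\mathcal F$, with the following property. For each $f\in\mathfrak c(\lambda,\Sigma)$, some $M\in R\otimes R$ satisfies
$$M(x,q^\lambda x)=f(x),\qquad M(x,q^\nu x)=0\quad\text{for }\nu\in\Sigma\setminus W\lambda.$$

*Proof.* Consider the functions $K\in B\otimes B$ that vanish on the graphs of all maps $x\mapsto q^\nu wx$ with $(\nu,w)\in\Sigma\times W$ and $(\nu,w)\ne(\lambda,1)$. Their restrictions $K(x,q^\lambda x)$ form an ideal. If $x\notin\mathcal F$, then $(x,q^\lambda x)$ lies on none of these graphs, so $x$ is not a common zero. Take $M(x,x')=\sum_{w,w'}K(wx,w'x')$. $\square$

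*Lemma* 6.1.2. Let $J\subset A$ be a two-sided ideal. Suppose that $J\supset E_\lambda(\mathfrak a)$ for some regular dominant $\lambda$ and some nonzero ideal $\mathfrak a\subset B$. Then $J=A$.

*Proof.* First, if $p\in B$ and $p(x_0)\ne0$, then some element of $\pi(pB)$ is nonzero at $x_0$. Indeed, the functional $f\mapsto\pi(f)(x_0)$ factors through the fibre of $T\to T/W$, whose ring is a product of local rings indexed by $Wx_0$. The functional is nonzero, and it is $W$-invariant up to multiplication of $f$ by signed monomials. So it is nonzero on each local factor.

Next, let $K=\sum f_i\otimes f_i'$ vanish on the graphs of all $w\ne1$, and put $k(x)=K(x,x)$. Then
$$\sum_iE_\lambda\big(f\,D^\lambda(f_i)\big)\sum_{w}w\big(f_i'\,m_{-\lambda}D^{-\lambda}\big)=\pi\big(f\,m_\lambda\,D^\lambda(k\,m_{-\lambda})\big).\tag{6.1.1}$$
Taking $f\in\mathfrak a$, we find that $J$ contains a nonzero $p\in R$. Hence $J$ contains $E_\lambda(f)\,p=E_\lambda(fD^\lambda(p))$ for every regular dominant $\lambda$ and every $f\in B$.

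Any point of $T/W$ has a representative $x_0$ with $|x_0^\alpha|\le1$ for all $\alpha>0$. By Zariski density, choose $\lambda$ regular dominant with $p(q^\lambda x_0)\ne0$. The point $q^\lambda x_0$ has trivial stabilizer in $W$, so we can choose $K$ with $k(q^\lambda x_0)\ne0$.

The function $m_\lambda D^\lambda(m_{-\lambda})$ is also nonzero at $x_0$. This is because, for $\alpha>0$ and $0\le j<\alpha(\lambda)$,
$$|tq^jx_0^\alpha|<1<|tq^{j-\alpha(\lambda)}x_0^{-\alpha}|.$$
By (6.1.1), some element of $J\cap R$ is nonzero at $x_0$. The Nullstellensatz gives $1\in J$. $\square$

**6.2. Proportionality.** Put $\tau=\operatorname{Tr}^\vee\circ S$ and $\langle b,a\rangle=\tau(\rho(b)a)$. By Propositions 3.2.2 and 5.3.1, this is a positive Hermitian form. Its definition and Hermitian symmetry give
$$\langle bc,a\rangle=\langle b,\rho(c)a\rangle,\qquad \langle b,ac\rangle=\langle\rho(c)b,a\rangle.\tag{6.2.1}$$

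*Proposition* 6.2.1. The functional $\tau$ is a multiple of $\operatorname{Tr}$.

*Proof. Step 1: spectral measures.* Fix a regular dominant $\lambda$, and put $T_\lambda=v^{-\lambda}T_c$ and $U_\lambda=T_\lambda\setminus\mathcal F$. Let $f\mapsto f^\dagger$ be the involution of $B$ given by complex conjugation on $T_\lambda$.

By (6.2.1), the adjoint of $f\otimes f'\in R\otimes R$ is $f'^*\otimes f^*$. On the functions $M(x,q^\lambda x)$, this operation is $\dagger$. Put $\mathfrak c=\mathfrak c(\lambda,W\lambda)$ and $\varphi(f)=\langle E_\lambda(1),E_\lambda(f)\rangle$. Lemma 6.1.1 then gives
$$\langle E_\lambda(f),E_\lambda(f')\rangle=\varphi(f^\dagger f')\qquad(f\in\mathfrak c,\ f'\in B).$$
For $f\in\mathfrak c$, the functional $p\mapsto\varphi(f^\dagger fp)$ is therefore nonnegative on all $p^\dagger p$. By Bochner's theorem it is a finite positive measure $\varphi_f$ on $T_\lambda$. Since $|f'|^2\varphi_f=|f|^2\varphi_{f'}$, there is a positive measure $\phi$ on $U_\lambda$ with $\varphi_f|_{U_\lambda}=|f|^2\phi$ for all $f\in\mathfrak c$.

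Let $\mathfrak a_\lambda$ be the product of $\mathfrak c$ with the ideals of the finitely many fixed loci that meet $T_\lambda$. Its zero set lies in $\mathcal F$. For $f\in\mathfrak a_\lambda$, the measure $\varphi_f$ gives no mass to $\mathcal F$. So $E_\lambda(f)\mapsto f$ identifies the completion of $E_\lambda(\mathfrak a_\lambda)$ with $L^2(U_\lambda,\phi)$.

Orthogonal projection defines an $R\otimes R$-linear map $\Pi:A\to L^2(U_\lambda,\phi)$. We claim that
$$\Pi(b)=b_\lambda\delta_+/m_\lambda.$$
Let $\Sigma$ contain $W\lambda$ and the support of $b$. Consider those $f\in\mathfrak c(\lambda,\Sigma)$ for which $fb_\lambda\delta_+/m_\lambda\in\mathfrak a_\lambda$. They have no common zero outside $\mathcal F$. For the corresponding $M$, we have $M\cdot b=E_\lambda(fb_\lambda\delta_+/m_\lambda)$. Applying $\Pi$ proves the claim.

The function $\Delta_\lambda(v^\lambda x)$ is continuous and strictly positive on $T_\lambda$. Define the positive measure
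$$\eta_\lambda=|e_\lambda\delta_+/m_\lambda|^2\,\Delta_\lambda(v^\lambda x)^{-1}\,\phi.$$
It is finite, since there is a $b$ with $g_\lambda(b)=1$ and $\Pi(b)\in L^2$. Write $a^{(\lambda)}=a_\lambda D^\lambda$. By (3.1.1),
$$\langle b,a\rangle=\int_{U_\lambda}\big(g_\lambda(b)^*g_\lambda(a)\Delta_\lambda\big)(v^\lambda x)\,d\eta_\lambda=\int_{U_\lambda}\Delta_0\;a^{(\lambda)}\rho(b)^{(-\lambda)}\,d\eta_\lambda\tag{6.2.2}$$
whenever at least one of $a$ and $b$ lies in $E_\lambda(\mathfrak a_\lambda)$.

*Step 2: analytic continuation.* Let $\kappa$ be the coweight with $\alpha_i(\kappa)=n$ for all simple roots, where $n$ is large. Let $\Omega$ be the set of $\lambda$ with $1\le\alpha_i(\lambda)\le n-1$ for all $i$. Take $f\in\prod_{\lambda\in\Omega}\mathfrak a_\lambda$ and $f'\in\mathfrak a_\kappa$. For $\lambda\in\Omega$, put
$$a=E_\lambda(f),\qquad b=E_\kappa(f'),\qquad c=E_{\kappa-\lambda}(\delta_+).$$
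Since $\lambda$ and $\kappa-\lambda$ are regular dominant,
$$(ac)^{(\kappa)}=a^{(\lambda)}c^{(\kappa-\lambda)}=E_\kappa(f)^{(\kappa)},\qquad (c\rho(b))^{(-\lambda)}=c^{(\kappa-\lambda)}\rho(b)^{(-\kappa)}.$$
Evaluate the left side of $\langle b,ac\rangle=\langle\rho(c)b,a\rangle$ by (6.2.2) for $\kappa$, and the right side by (6.2.2) for $\lambda$. This gives
$$\int\Psi\,d\eta_\kappa=\int\Psi\,d\eta_\lambda,\qquad \Psi(x)=\big(g_\kappa(E_\kappa(f'))^*\,g_\kappa(E_\kappa(f))\,\Delta_\kappa\big)(v^\kappa x).$$
The function $\Psi$ does not depend on $\lambda$. It is holomorphic where $1\le|x^{\alpha_i}|\le v^{-n}$ for all $i$. As $f$ and $f'$ vary, these functions have no common zero there outside $\mathcal F$, because $\mathcal F$ is stable under $x\mapsto q^{-\kappa}/\bar x$.

Replacing $f$ by $x^{-\mu}f$ shows that the moments $\psi_\mu=\int x^{-\mu}\Psi\,d\eta_\lambda$ are independent of $\lambda\in\Omega$. The terms of $\sum\psi_\mu x^\mu$ are bounded on each $T_\lambda$ with $\lambda\in\Omega$. So the series converges where $v^{-1}<|x^{\alpha_i}|<v^{1-n}$. On each $T_\lambda$ in this domain, its sum is the density of $\Psi\eta_\lambda$.

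Divide by $\Psi$, and vary $f$, $f'$ and $n$. The resulting meromorphic functions agree, since they agree almost everywhere on a real torus. We obtain a meromorphic function $h$ on the domain $|x^{\alpha_i}|>v^{-1}$, holomorphic outside $\mathcal F$, such that
$$\eta_\lambda=h\cdot(\text{Haar measure})\qquad\text{whenever all }\alpha_i(\lambda)\ge2.$$

*Step 3: $h$ is constant.* The function $h$ is real on these tori. By Schwarz reflection, $h(x)$ is the complex conjugate of $h(q^{-\lambda}/\bar x)$ wherever both are defined. Comparing two large values of $\lambda$ gives $h(q^\nu x)=h(x)$ for $\nu\in\Lambda$. Thus $h$ extends to a meromorphic function on the compact torus $T/q^\Lambda$.

Suppose that $Z\subset T$ is a component of its polar divisor. Then $Z$ is a component of the fixed locus of some $x\mapsto q^\nu wx$, with $w$ a reflection. So $Z$ is a coset of the identity component of $T^w$, and it meets $v^\nu T_c$ in a real hypersurface.

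After translating by $q^\Lambda$, we may assume that $Z$ meets some $T_\lambda$ with all $\alpha_i(\lambda)\ge2$ in a real hypersurface. Near a general point of this hypersurface, $|h|$ grows at least like the inverse of the distance to it. This contradicts the finiteness of $\eta_\lambda$. Hence $h$ is holomorphic, and therefore constant.

*Step 4.* Compare (6.2.2) with (3.2.1), for a fixed $\lambda$ with all $\alpha_i(\lambda)\ge2$. There is a real constant $C$ such that $\langle b,a\rangle=C\,I(b,a)$ for all $b\in A$ and $a\in E_\lambda(\mathfrak a_\lambda)$. Both forms satisfy (6.2.1), so the radical of $\langle\ ,\ \rangle-C\,I$ is a two-sided ideal. By Lemma 6.1.2 it is all of $A$. $\square$

**6.3. Normalization.**

*Proof of Theorem* 6.0.1. We have $\operatorname{Tr}^\vee\circ S=C\operatorname{Tr}$, where $C=\operatorname{Tr}^\vee(1)/\operatorname{Tr}(1)$. Exchanging $\mathfrak g$ and $\mathfrak g^\vee$ inverts $C$, so it suffices to prove $C\ge1$.

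On $T_c$ we have $(q)_\infty^{2r}\Delta_0=Z_0\,|\delta|^2|\Gamma|^2$, where
$$Z_0=\frac{(q)_\infty^{2r}}{(vy)_\infty^r\,(v/y)_\infty^r},\qquad \Gamma=\prod_{\alpha>0}\frac{(qx^{-\alpha})^2_\infty}{(vyx^{-\alpha})_\infty\,(vy^{-1}x^{-\alpha})_\infty}.$$
The function $1/\Gamma$ is a power series in the $x^{-\alpha_i}$ with constant term $1$, and it converges uniformly on $T_c$. Let $p=\sum p_\beta x^{-\beta}$ be a truncation of it. For $\mu=n\rho_{\mathfrak g}$ with $n$ large, put
$$f_n=\sum_\beta p_\beta\,\chi_{\mu-\beta}=\delta^{-1}\sum_{w}\operatorname{sgn}(w)\,w(x^{\mu+\rho_{\mathfrak g}}p).$$
By the Riemann–Lebesgue lemma, the cross terms between distinct Weyl group elements vanish in the limit. Hence
$$\lim_{n\to\infty}I(f_n,f_n)=Z_0\int_{T_c}|p\,\Gamma|^2.$$

On the other hand, $S(f_n)=H^\vee_{f_n}$ has leading term $(\mu,1)$, by Lemma 5.2.1. Keeping only the orbit $W\mu$ in (3.2.1) gives
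$$C\,I(f_n,f_n)=I^\vee(Sf_n,Sf_n)\ \ge\ (q)_\infty^{2r}\int\Delta^\vee_\mu\ \longrightarrow\ Z_0.$$
Thus $C\int|p\Gamma|^2\ge1$. Letting $p$ tend to $1/\Gamma$ gives $C\ge1$. $\square$

## 7. Invariance of the canonical basis

We return to the coefficient ring $\Bbbk$, and put $\mathsf J(\lambda,\mu)=(\mu,-\lambda)$.

**7.1. Transformation of the charges.**

*Theorem* 7.1.1. $S(L_\gamma)=L^\vee_{\mathsf J\gamma}$ for every $\gamma\in(P^\vee\times P)/W$.

*Proof.* By Proposition 5.3.1 and Theorem 6.0.1, the element $S(L_\gamma)$ is bar invariant and has norm $1+O(s)$. Theorem 4.0.1(2) gives a permutation $\varsigma$ of the set of labels, and signed powers $\epsilon_\gamma$ of $y^{1/2}$, such that
$$S(L_\gamma)=\epsilon_\gamma\,L^\vee_{\mathsf J\varsigma(\gamma)}.$$

Specialize to $t^{1/2}=1$, inverting $|W|$. Then $e_\lambda=1$, $T_i=\sigma_{\beta_i}$ and $Y^\lambda=D^{-\lambda}$. By Lemma 5.1.1, every element of $A$ becomes a finite combination of the monomials
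$$X_{(\lambda,\mu)}=v^{\langle\lambda,\mu\rangle}x^\mu D^\lambda.$$
By (H4) and the definition of $\jmath$, the map $S$ becomes $X_\gamma\mapsto X_{\mathsf J\gamma}$.

In the specialization of $L_{\lambda,\mu}$, the monomials in the orbit of $(\lambda,\mu)$ have coefficient $1$. Every other monomial $X_{(\lambda',\mu')}$ that occurs satisfies
$$|\lambda'|<|\lambda|,\qquad\text{or}\qquad |\lambda'|=|\lambda|\ \text{ and }\ |\mu'|<|\mu|.\tag{7.1.1}$$

Let $\gamma=(\lambda,\mu)$, and suppose that $\varsigma(\gamma)=(\lambda',\mu')$ is a different label. Since $X_{\mathsf J\varsigma(\gamma)}$ occurs in $S(L_\gamma)$, the monomial $X_{\varsigma(\gamma)}$ occurs in $L_\gamma$. So (7.1.1) holds. Since $X_{\mathsf J\gamma}$ occurs in $L^\vee_{\mathsf J\varsigma(\gamma)}$, we also have $|\mu|\le|\mu'|$. Therefore $|\lambda'|<|\lambda|$.

A permutation preserves its set of non-fixed points. Iterating $\varsigma$ would thus give an infinite decreasing sequence of norms in a lattice, which is impossible. Hence $\varsigma$ is the identity.

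Finally, comparing coefficients of $X_{\mathsf J\gamma}$ shows that $\epsilon_\gamma$ becomes $1$ at $y^{1/2}=v^{-1/2}$. So $\epsilon_\gamma=1$. $\square$

*Example* 7.1.2. Applying the theorem for $\mathfrak g^\vee$ to Wilson operators gives $L_{\lambda,0}=H_{\chi_\lambda}$. So the 't Hooft operators are the Macdonald operators of irreducible characters, and they multiply like representations of $\mathfrak g^\vee$.

**7.2. Global forms.** Let $Q$ and $Q^\vee$ be the root and coroot lattices. By Lemma 2.2.1, the algebra $A$ is graded by $(P^\vee\times P)/(Q^\vee\times Q)$. By uniqueness in Theorem 4.0.1, each $L_\gamma$ is homogeneous.

For any lattice $\mathsf L$ between $Q^\vee\times Q$ and $P^\vee\times P$, the $L_\gamma$ with $\gamma\in\mathsf L$ therefore span a subalgebra $A_{\mathsf L}$, and
$$S(A_{\mathsf L})=A^\vee_{\mathsf J\mathsf L}.$$
This covers all global forms and discrete theta angles in the sense of [AST13].

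*Proof of Theorem* 1.4.2. Let $G$ be connected reductive, with derived Lie algebra $\mathfrak g$. Decompose a charge rationally as $\gamma=\gamma'+\gamma''$, with $\gamma'\in P^\vee\times P$ and $\gamma''$ fixed by $W$.

The algebra $A(G,\operatorname{Lie}G)$ is graded by charges modulo $Q^\vee\times Q$. By Lemma 2.2.1, its piece of degree $\gamma$ is $X_{\gamma''}$ times the piece of $A$ of degree $\gamma'$. The monomials $X_{\gamma''}$ commute with $A$. By uniqueness, $L_\gamma=L_{\gamma'}X_{\gamma''}$.

The trace vanishes on this piece if $\gamma''\ne0$. If $\gamma''=0$, it is the trace of $A$ times a factor depending only on the dimension of the centre.

The map $\mathsf J$ preserves the skew pairing of charges. So $aX_{\gamma''}\mapsto S(a)X_{\mathsf J\gamma''}$ is an isomorphism onto $A(G^\vee,\operatorname{Lie}G^\vee)$. Theorems 6.0.1 and 7.1.1 give its stated properties. $\square$

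**7.3. The duality group.** Let $\mathfrak g$ be simple. Let $\mathsf b:P^\vee\to P$ be the $W$-equivariant map with $\mathsf b\alpha^\vee=\alpha$ for long roots. Then $\mathsf b\alpha^\vee\in\mathbb Z\alpha$ for every root. The shift of the theta angle is the automorphism of $\mathcal D$ given by
$$\mathsf T(x^\mu)=x^\mu,\qquad \mathsf T(D^\lambda)=v^{\langle\lambda,\mathsf b\lambda\rangle}x^{\mathsf b\lambda}D^\lambda.$$

*Corollary* 7.3.1. The map $\mathsf T$ preserves $A$ and $\operatorname{Tr}$, and $\mathsf T(L_{\lambda,\mu})=L_{\lambda,\mu+\mathsf b\lambda}$. If $\mathfrak g$ is simply laced, then $M\cdot L_\gamma=L_{M\gamma}$ defines an action of $SL_2(\mathbb Z)$ on $A$ by trace-preserving algebra automorphisms.

*Proof.* For $\lambda$ and $\lambda'$ as in Lemma 2.2.1, the multipliers of $D^\lambda$ and $D^{\lambda'}$ differ by an integral power of $q^{-k}x^\alpha$. So $\mathsf T$ preserves $A$. It multiplies $g_\lambda$ by $u^{\mathsf b\lambda}$, which proves the first assertion.

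In the simply laced case, $\mathsf b$ identifies $A^\vee$ with $A$. The automorphisms $S$ and $\mathsf T$ then act on labels by generators of $SL_2(\mathbb Z)$. The relations hold because they hold on the basis. $\square$

**7.4. The spectrum of the 't Hooft operators.** Fix $0<s<1$ and $|y^{1/2}|=1$. Let
$$\mathcal H=\Big(\bigoplus_{\lambda\in\Lambda}L^2(T_c,\Delta_\lambda)\Big)^W,$$
with the inner product (3.2.1). This is the Hilbert space used for Schur quantization in [GT24].

*Corollary* 7.4.1. The map $a\mapsto(g_\lambda(a))_\lambda$ has dense image in $\mathcal H$, and $S$ extends to a unitary isomorphism $\mathcal H\to\mathcal H^\vee$. It carries left multiplication by $H_f$ to multiplication by $f(v^\mu u^{-1})$ on the summand indexed by $\mu$.

*Proof.* The $W_\lambda$-invariant Laurent polynomials are dense in $L^2(T_c,\Delta_\lambda)^{W_\lambda}$. Density of $A$ therefore follows from Lemma 2.2.3, by induction on $|\lambda|$. The remaining statements follow from Proposition 5.3.1, Theorem 6.0.1 and (5.3.1). $\square$

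## REFERENCES

[AST13] O. Aharony, N. Seiberg, Y. Tachikawa. Reading between the lines of four-dimensional gauge theories. *JHEP* 08 (2013) 115.

[BFM05] R. Bezrukavnikov, M. Finkelberg, I. Mirković. Equivariant homology and K-theory of affine Grassmannians and Toda lattices. *Compos. Math.* 141 (2005).

[BFN18] A. Braverman, M. Finkelberg, H. Nakajima. Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II. *Adv. Theor. Math. Phys.* 22 (2018).

[BLL+15] C. Beem, M. Lemos, P. Liendo, W. Peelaers, L. Rastelli, B. van Rees. Infinite chiral symmetry in four dimensions. *Comm. Math. Phys.* 336 (2015).

[But20] D. Butson. Equivariant localization in factorization homology and applications in mathematical physics II: Gauge theory applications. arXiv:2011.14978.

[Che95] I. Cherednik. Macdonald's evaluation conjectures and difference Fourier transform. *Invent. Math.* 122 (1995).

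[CW23] S. Cautis, H. Williams. Canonical bases for Coulomb branches of 4d $\mathcal N=2$ gauge theories. arXiv:2306.03023.

[FT19] M. Finkelberg, A. Tsymbaliuk. Multiplicative slices, relativistic Toda and shifted quantum affine algebras. *Progr. Math.* 330 (2019).

[Gai26] D. Gaiotto. $K_{\mathfrak q}$-algebras. arXiv:2609.38702.

[GKL12] D. Gang, E. Koh, K. Lee. Line operator index on $S^1\times S^3$. *JHEP* 05 (2012) 007.

[GKV97] V. Ginzburg, M. Kapranov, E. Vasserot. Residue construction of Hecke algebras. *Adv. Math.* 128 (1997).

[GT24] D. Gaiotto, J. Teschner. Schur quantization and complex Chern–Simons theory. arXiv:2406.09171.

[HLO25] Y. Hatsuda, H. Lin, T. Okazaki. $\mathcal N=4$ line defect correlators of type BCD. arXiv:2502.18110.

[Kap06a] A. Kapustin. Wilson–'t Hooft operators in four-dimensional gauge theories and S-duality. *Phys. Rev. D* 74 (2006).

[Kap06b] A. Kapustin. Holomorphic reduction of $\mathcal N=2$ gauge theories, Wilson–'t Hooft operators, and S-duality. arXiv:hep-th/0612119.

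[Kly24] D. Klyuev. A different approach to positive traces on generalized $q$-Weyl algebras. arXiv:2406.13120.

[Kly26] D. Klyuev. Residue construction of quantized Coulomb branches. arXiv:2608.01379.

[KS09] A. Kapustin, N. Saulina. The algebra of Wilson–'t Hooft operators. *Nucl. Phys. B* 814 (2009).

[KV25] D. Klyuev, J. Vulakh. Positive traces on certain $SL(2)$ Coulomb branches. arXiv:2507.19447.

[Lia26] S. Liang. A coherent version of geometric Satake equivalence for type A. arXiv:2601.07390.

[Lus93] G. Lusztig. *Introduction to quantum groups.* Birkhäuser, 1993.

[Mac03] I. G. Macdonald. *Affine Hecke algebras and orthogonal polynomials.* Cambridge University Press, 2003.

[Sch12] O. Schiffmann. On the Hall algebra of an elliptic curve, II. *Duke Math. J.* 161 (2012).

[Tan26] X. Tang. Uniform localization and boundary corrections for two-node quiver Coulomb branches. arXiv:2611.06509.

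[VV10] M. Varagnolo, E. Vasserot. Double affine Hecke algebras and affine flag manifolds, I. In *Affine flag manifolds and principal bundles*, Birkhäuser, 2010.
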